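\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Htr}{H^2_{\mathrm{tr}}}
\newcommand{\alb}{\mathfrak{a}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spin}{Spin}
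\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\ch}{ch}

\title[K3 surfaces of Picard rank 15]{K3 surfaces of Picard rank 15 and quantized varieties of generalized Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Kuga-Satake correspondence is algebraic, and that the Hodge conjecture holds for all powers, for each K3 surface whose rational transcendental lattice embeds into $\U^{\oplus4}\oplus\langle-k\rangle$ with $k$ dividing $6$. This gives countably many $5$-dimensional families of general Picard rank $15$. They contain every K3 surface of Picard rank $15$ whose discriminant is not divisible by the square of a prime $p\geq5$. The cycles are obtained by quantizing a Lagrangian correspondence between varieties of generalized Kummer type.
\end{abstract}

\maketitle

\section{Introduction}

The Kuga-Satake variety of a projective K3 surface $S$ is an abelian variety $\KS(S)$ which comes with an embedding of Hodge structures $\Htr(S,\QQ)\hookrightarrow H^2(\KS(S)^2,\QQ)$, the Kuga-Satake correspondence \cite{Del}. The Hodge conjecture predicts that this embedding is algebraic. Let $\U$ be the hyperbolic plane. Floccari \cite{Flo} proved the prediction, together with the Hodge conjecture for all powers of $S$, when $\Htr(S,\QQ)$ embeds isometrically into $\U^{\oplus3}_\QQ\oplus\langle-m\rangle_\QQ$ for some $m>0$. These surfaces form $4$-dimensional families, and their Picard rank is at least $16$.

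The bound $16$ is inherent in that proof, which relates $S$ to a projective variety of generalized Kummer type and applies results of O'Grady \cite{OG}, Markman \cite{Mar23}, Voisin \cite{Voi} and Varesco \cite{Var}. Such varieties have only four moduli. In this article we use their noncommutative deformations to gain a fifth one.

\begin{theorem}\label{thm:main}
Let $S$ be a projective $\mathrm{K}3$ surface. Assume that there is an isometric embedding
\[
\Htr(S,\QQ)\hookrightarrow \U^{\oplus4}_\QQ\oplus\langle-k\rangle_\QQ
\]
for some $k\in\{1,2,3,6\}$. Then:
\begin{enumerate}[label=(\roman*)]
\item the Kuga-Satake correspondence of $S$ is algebraic;
\item the Hodge conjecture holds for all powers of $S\times\KS(S)$.
\end{enumerate}
\end{theorem}

The hypothesis forces the Picard rank $\rho(S)$ to be at least $15$. In this range it is a mild condition.

\begin{corollary}\label{cor:main}
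The conclusions of Theorem \ref{thm:main} hold if $\rho(S)\geq16$. They also hold if $\rho(S)=15$ and each prime $p\geq5$ dividing the discriminant of $\NS(S)$ does so with odd exponent. Moreover, every $\mathrm{K}3$ surface of Picard rank $15$ has the same rational transcendental Hodge structure, up to a rescaling of the form, as a surface to which the theorem applies.
\end{corollary}

For instance, the corollary applies to all quartic surfaces with $14$ nodes, and to double planes branched along a conic and four lines.

Paranjape \cite{Par} treated the first family of general Picard rank $16$. In lower Picard rank there are results for surfaces with non-symplectic automorphisms, such as \cite{BL}. To our knowledge, no complete family of lattice polarized K3 surfaces of dimension greater than $4$ was known to satisfy (i). The later works \cite{FF1,FF2,WW} extend \cite{Flo} to Chow motives and to the whole cohomology of varieties of generalized Kummer type, and they also concern $4$-dimensional families. A proof of (i) for all K3 surfaces was announced in \cite{OAI2}, but it has been withdrawn, and we make no use of it.

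Our result falls short of all surfaces of Picard rank $15$. Let $d$ be the discriminant of $\NS(S)$. We miss exactly those $S$ for which none of the four fields $\QQ(\sqrt{-kd})$, $k\mid 6$, splits the even Clifford algebra of $\Htr(S,\QQ)$. We obtain nothing for $\rho(S)\leq14$.

We now outline the proof. Short exact sequences of stable sheaves on an abelian surface define a Lagrangian correspondence $L$ in $A\times\Sigma\times K$. Here $A$ is an abelian fourfold, $\Sigma$ is a K3 surface, and $K$ is a product of two varieties of generalized Kummer type. Being Lagrangian, $L$ survives when the three factors are quantized. We compose $L$ with its transpose to eliminate $K$, and we show that the result is nontrivial by means of the vertex operators of Carlsson and Okounkov \cite{CO}. Fourier-Mukai transforms then turn the quantizations of $A\times A$ and $\Sigma$ into ordinary projective deformations of an abelian eightfold and of a K3 surface. The latter is generic in a $5$-dimensional family, and it is related to the eightfold by an algebraic cycle.

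Correspondences defined by exact sequences go back to Nakajima \cite{Nak}, Yoshioka \cite{Yos} and Markman \cite{Mar01}. The exchange of commutative and noncommutative deformations under Fourier-Mukai transforms is studied in \cite{Toda,BBP,ABP}. It also underlies Markman's constructions of Weil classes \cite{Mar23,Mar25}, which were our model.

\section{Quantizations}

\subsection{}\label{ss:lift}
Let $Y$ be a projective manifold with trivial canonical bundle. By a quantization of $Y$ we mean a DQ-algebroid $\cQ$ over $\CC[[\hbar]]$ in the sense of \cite{KS}, with an identification of its reduction modulo $\hbar$ with $\OO_Y$. Locally, $\cQ$ is given by a star product on $\OO_Y[[\hbar]]$.

We say that $F\in D^b(Y)$ \emph{lifts} if it is the derived reduction of a bounded complex of $\cQ$-modules with coherent cohomology. A class in $H^\bullet(Y,\QQ)$ is \emph{liftable} if it is a rational combination of Mukai vectors $v(F)=\ch(F)\sqrt{\mathrm{td}_Y}$ of objects which lift.

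Duality and convolution preserve coherence and commute with reduction; see \cite[Chapter 3]{KS}, in particular Theorem 3.2.1 there. Hence, if $\alpha$ is liftable for $\cQ$, its dual $\alpha^\vee$ is liftable for $\cQ^{\mathrm{op}}$. If $\alpha$ and $\alpha'$ are liftable for $\cQ_1\boxtimes\cQ_2$ and $\cQ_2^{\mathrm{op}}\boxtimes\cQ_3$, then $\pr_{13*}(\alpha\cdot\alpha')$ is liftable for $\cQ_1\boxtimes\cQ_3$.

\begin{lemma}\label{lem:comm}
Let $\cQ$ be a quantization of a $\mathrm{K}3$ surface or abelian variety $Y$, and assume that the structure sheaf of some point lifts. Then the local algebras of $\cQ$ are commutative, so that $\cQ$ is a gerbe on a formal deformation $\mathcal{Y}$ of $Y$.
\end{lemma}
\begin{proof}
Suppose that the algebras are commutative modulo $\hbar^i$. Then $\hbar^{-i}[\,,\,]$ reduces to a global bivector field on $Y$. Commutators act by zero on a module which is free of rank one over $\CC[[\hbar]]$, so this field vanishes at a point. Since $\bigwedge^2T_Y$ is trivial, the field is zero. We conclude by induction on $i$.
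\end{proof}

In this situation, if $E$ and $F$ lift, then $F\otimes E^\vee$ extends to an untwisted perfect complex on $\mathcal{Y}$. The same holds on a product of two such quantizations.

\begin{theorem}[\cite{ABP,Toda}]\label{thm:ABP}
Let $D^b(Y)\to D^b(Y')$ be an equivalence whose kernel is a coherent sheaf. Each quantization $\cQ$ of $Y$ determines a quantization $\cQ'$ of $Y'$ such that the kernel lifts for $\cQ^{\mathrm{op}}\boxtimes\cQ'$. Modulo $\hbar^2$, quantizations are classified by
\[
HH^2(Y)=H^0(\textstyle\bigwedge^2T_Y)\oplus H^1(T_Y)\oplus H^2(\OO_Y),
\]
and $\cQ\mapsto\cQ'$ induces a linear isomorphism $HH^2(Y)\cong HH^2(Y')$.
\end{theorem}

\subsection{}\label{ss:twist}
A holomorphic symplectic manifold $(Y,\sigma)$ has a canonical quantization $\cQ_Y$, constructed in \cite{PS}. It is compatible with products and \'etale covers, and its opposite is the canonical quantization of $(Y,-\sigma)$.

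We will twist $\cQ_Y$ by a class $b=b_0+b_+$, with $b_0\in H^{1,1}(Y)$ and $b_+\in\hbar H^2(Y,\CC)[[\hbar]]$. As $H^1(Y,\OO^*/\CC^*)=F^1H^2(Y,\CC)$, the class $b_0$ is represented by local units $g_{ij}$ whose coboundary $c_{ijk}$ is constant. These define a $c_{ijk}$-twisted line bundle $\OO(b_0)$ with first Chern class $b_0$. Let $\cQ^b_Y$ be the algebroid whose modules are the $\cQ_Y$-modules twisted by the constant cocycle $c_{ijk}\exp(b_{+,ijk})$. We identify its reduction with $\OO_Y$ by tensoring with $\OO(b_0)^{-1}$.

\begin{remark}\label{rmk:first}
With this identification, the gluing isomorphisms of $\cQ_Y$ get composed with conjugation by $g_{ij}^{\pm1}$, which is $1\pm\hbar\{\log g_{ij},-\}$ modulo $\hbar^2$. Thus the class of $\cQ_Y^b$ in $HH^2(Y)/H^2(\OO_Y)$ is the sum of the class of $\cQ_Y$, whose bivector part is nonzero, and of a fixed nonzero multiple of $\sigma^{-1}(b_0)\in H^1(T_Y)$.
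\end{remark}

\begin{theorem}[\cite{DS}]\label{thm:DS}
Let $L$ be a Lagrangian submanifold of a holomorphic symplectic manifold $Y$, not necessarily compact. There is a coherent $\cQ_Y$-module along $L$ without $\hbar$-torsion, twisted by the $\pm1$-gerbe of square roots of $\omega_L$, whose reduction is the twisted line bundle $\omega_L^{1/2}$.
\end{theorem}

We need a variant which allows some singularities.

\begin{proposition}\label{prop:lift}
Let $L$ be a projective local complete intersection of pure dimension $\frac12\dim Y$, and let $j\colon L\to Y$ be finite. Assume that $j$ is an \'etale cover of a Lagrangian submanifold over the complement of a closed subvariety $R\subset Y$, which is empty or of dimension at most $\dim L-3$. Assume that $j^*b_+=0$ and that $\frac12c_1(\omega_L)-j^*b_0\in H^2(L,\CC)$ comes from an integral class. Then there is a line bundle $\mathcal{L}$ on $L$ with this first Chern class such that $j_*\mathcal{L}$ lifts for $\cQ_Y^b$. The same holds for any twist of $\mathcal{L}$ by a flat line bundle.
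\end{proposition}
\begin{proof}
The hypotheses say that the cocycle defining $\cQ^b_Y$ is cohomologous on $L$ to the sign cocycle of local square roots of $\omega_L$. A choice of constant cochain relating them makes $\mathcal{L}=\omega_L^{1/2}\otimes j^*\OO(b_0)^{-1}$ an ordinary line bundle on $L$. Changing the cochain twists $\mathcal{L}$ by an arbitrary flat line bundle. The same cochain turns the module of Theorem \ref{thm:DS}, pulled back to the cover, into a $\cQ^b_Y$-module. Its direct image $\mathcal{M}$ lifts $j_*\mathcal{L}$ over $Y\setminus R$.

Let $\iota$ be the inclusion of $Y\setminus R$. The sheaf $j_*\mathcal{L}$ is Cohen-Macaulay of dimension $\dim L$, so its local cohomology along $R$ vanishes in degrees at most $2$ \cite[\S1]{ST}. This means that $\iota_*\iota^*j_*\mathcal{L}=j_*\mathcal{L}$ and $R^1\iota_*\iota^*j_*\mathcal{L}=0$. We get exact sequences
\[
0\to j_*\mathcal{L}\to\iota_*(\mathcal{M}/\hbar^{i+1})\to\iota_*(\mathcal{M}/\hbar^{i})\to0.
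\]
The inverse limit is complete, has no $\hbar$-torsion and reduces to $j_*\mathcal{L}$. It is therefore coherent \cite[\S1.2]{KS}.
\end{proof}

\section{The Kuga-Satake construction}

\subsection{}
Let $T$ be a polarized rational Hodge structure of K3-type. Its Kuga-Satake variety has $H^1(\KS(T),\QQ)=C^+(T)$, the even Clifford algebra. The Kuga-Satake correspondence sends $x\in T$ to the endomorphism $a\mapsto xax_0$ of $C^+(T)$, for a fixed non-isotropic $x_0\in T$. A polarization turns it into a map $T\to H^1(\KS(T),\QQ)^{\otimes2}$.

\begin{remark}\label{rmk:funct}
For a K3 surface $S$, algebraicity of the correspondence is unaffected if $\Htr(S,\QQ)$ is enlarged by primitive divisor classes. It passes from $S'$ to $S$ if there is an algebraic Hodge similitude $\Htr(S,\QQ)\to\Htr(S',\QQ)$. See \cite{Var23} and \cite[\S3]{Flo}.
\end{remark}

For a generic surface, any relation to an abelian variety suffices. An analogous reduction for very general polarized K3 surfaces is in \cite{OAI1}.

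\begin{lemma}\label{lem:any}
Let $S$ be a projective $\mathrm{K}3$ surface such that $T=\Htr(S,\QQ)$ has dimension $7$ and Hodge group $\SO(T)$. Assume that an algebraic cycle induces a nonzero map $H^{2,0}(S)\to H^{2,0}(A)$, for some abelian variety $A$. Then the Kuga-Satake correspondence of $S$ is algebraic.
\end{lemma}
\begin{proof}
The cycle gives an algebraic embedding $T\hookrightarrow H^1(A,\QQ)^{\otimes2}$. The Lie algebra of the Hodge group of $A\times\KS(T)$ splits as $\so(T)\oplus\mathfrak{g}$, with $\mathfrak{g}$ acting trivially on $C^+(T)$. Accordingly, write $u+u'$ for the element which acts by $(p-q)/2$ on classes of type $(p,q)$.

Let $W\otimes W'$ be an irreducible constituent of $H^1(A,\CC)$, where $W$ is a nontrivial $\so(T)$-module of highest weight $(a_1,a_2,a_3)$. The extreme eigenvalues of $u$ on $W$ are $\pm a_1$, whereas $u+u'$ has eigenvalues $\pm\frac12$. So $W$ is the spin module and $u'=0$ on $W'$.

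It follows that $H^1(A,\QQ)=H'\oplus H''$, where $\so(T)$ acts trivially on $H''$ and the Hodge structure $H'$ embeds into a power of $C^+(T)$. The image of $T$ lies in $H'\otimes H'$. Morphisms of Hodge structures of weight $1$ are algebraic, so we obtain a nonzero algebraic morphism $T\to C^+(T)^{\otimes2}$.

Finally, $T_\CC$ occurs once in the tensor square of the spin module. Hence the morphisms of Hodge structures $T\to C^+(T)^{\otimes2}$ form an irreducible module over $\End(\KS(T))_\QQ^{\otimes2}$. The algebraic ones form a nonzero submodule, so all of them are algebraic.
\end{proof}

\subsection{}
The next statement shows that (i) implies (ii) in Theorem \ref{thm:main}. The first step of its proof is taken from \cite[\S3]{Flo}; related results are in \cite{Var}.

\begin{proposition}\label{prop:HC}
If the Kuga-Satake correspondence of a projective $\mathrm{K}3$ surface $S$ is algebraic, the Hodge conjecture holds for all powers of $S\times\KS(S)$.
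\end{proposition}
\begin{proof}
Put $W=H^2(S,\QQ)_{\mathrm{prim}}(1)$, and let $T\subset W$ be the transcendental part. The standard conjectures hold for $S\times\KS(S)$. Its homological motive therefore has a reductive Tannakian group $G$, and we must show that $G$ is the Mumford-Tate group \cite[\S2]{Flo}.

By hypothesis $G$ acts faithfully on $C^+(W)$. It commutes with right multiplications, which are endomorphisms of $\KS(S)$, so it acts by left multiplication by units. Since the Kuga-Satake correspondence is $G$-equivariant, conjugation by these units preserves $W$ and induces the action of $G$ on it. Thus $G\subset\mathrm{CSpin}(W)$. The scalars lie in the Mumford-Tate group, so it is enough to show that the image $\overline G\subset\SO(W)$ lies in the Hodge group of $W$.

A Hodge class in $\bigwedge^{\mathrm{ev}}W\cong C^+(W)$ gives an endomorphism of $\KS(S)$ by left multiplication, and so is fixed by $\overline G$. As $\dim W=21$ is odd, the same follows for $\bigwedge^{\mathrm{odd}}W$.

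Let $E$ be the field of Hodge endomorphisms of $T$. If $E$ is CM, it is generated by skew-adjoint elements, which are Hodge classes in $\bigwedge^2T$. Then $\overline G$ lies in the unitary group of $T$ over $E$. If $E$ is totally real, write $T_\CC=\bigoplus_\tau T_\tau$ for its eigenspaces. The lines $\det T_\tau$ lie in the complex span of the Hodge classes, so $\overline G_\CC\subset\prod_\tau\SO(T_\tau)$. In both cases the group found is the Hodge group, by \cite{Zar}.
\end{proof}

\section{A Lagrangian correspondence between varieties of generalized Kummer type}

\subsection{}\label{ss:moduli}
We recall some results of Mukai and Yoshioka; see \cite{Yos}. Let $X$ be an abelian surface with $\NS(X)=\ZZ H$, $H$ ample, and with symplectic form $\sigma$. We equip $H^\bullet(X,\ZZ)$ with the Mukai pairing, so that $H^{\mathrm{ev}}(X,\ZZ)\cong\U^{\oplus4}$.

Let $v$ be a primitive algebraic class of positive rank with $v^2\geq4$. The moduli space $M(v)$ of stable sheaves is smooth and projective of dimension $v^2+2$. It has a possibly twisted universal sheaf $\cF$, whose rational Chern character is defined up to the exponential of a class in $H^2(M(v),\QQ)$. For $x\in H^\bullet(X,\CC)$ even, resp.\ odd, let $\mu(x)$ be the component of $\langle x,\ch\cF\rangle$ of degree $2$, resp.\ $1$. Up to a universal constant, $\mu(\sigma)$ is Mukai's symplectic form.

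Put $J=X\times\widehat X$. The determinants of a sheaf and of its Fourier-Mukai transform define, after a choice of origin, the Albanese map $\alb\colon M(v)\to J$. There is an identification $H^1(J)=H^{\mathrm{odd}}(X)$, independent of $v$, under which $\alb^*=\mu$. The fibre $K(v)=\alb^{-1}(0)$ is of generalized Kummer type if $v^2\geq6$, and then $\mu$ is an isometry of $v^\perp$ onto its second cohomology. If $v^2=4$, the fibre is a K3 surface and $\mu\colon v^\perp\to H^2(K(v))$ multiplies the form by $2$.

The group $J$ acts on $M(v)$, and $\alb(gF)=\alb(F)+i_v(g)$ for an isogeny $i_v$. The map $J\times K(v)\to M(v)$ is a finite \'etale cover. For $x\in v^\perp$ we define $x_{J,v}\in H^2(J)$ by requiring that the pull-back of $\mu(x)$ be $i_v^*x_{J,v}+\mu(x)|_{K(v)}$.

\subsection{}
Let $\Spin$ be the complex spin group of $H^1(X)\oplus H^1(X)^\vee$. Its half-spin representations are $H^{\mathrm{ev}}(X)$ and $H^{\mathrm{odd}}(X)$. Triality gives an equivariant isomorphism
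\[
\tau\colon\textstyle\bigwedge^2H^{\mathrm{ev}}(X,\QQ)\xrightarrow{\ \sim\ }\bigwedge^2H^{\mathrm{odd}}(X,\QQ)=H^2(J,\QQ).
\]

\begin{theorem}[{\cite{Yos}, \cite[\S\S8--9]{Mar23}}]\label{thm:univ}
Let $(X,v)$ and $(X',v')$ be as above, with $v^2\geq6$, and identify the cohomology of $X$ and $X'$ by parallel transport. Let $g\in\Spin$ send $v$ to $v'$. There is an isomorphism of graded rings $\gamma_g\colon H^\bullet(M(v),\CC)\to H^\bullet(M(v'),\CC)$, compatible with integration, such that $g\otimes\gamma_g$ sends $\ch\cF$ to $\ch\cF'$ up to the exponential of a class of degree $2$.
\end{theorem}

The references provide $\gamma_g$ for one integral $g$ and for the integral stabilizer of $v$. The case of complex $g$ follows by Zariski density, because the K\"unneth components of $\ch\cF$ generate the cohomology ring.

\begin{lemma}\label{lem:alb}
\begin{enumerate}[label=(\roman*)]
\item If $v^2\geq6$, then $x_{J,v}=c_v\,\tau(v\wedge x)$ for a constant $c_v\in\QQ^*$.
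\item If real classes $y,z$ span a positive plane, then $\tau(y\wedge z)$ is nondegenerate. If moreover $y,z$ are algebraic, it is ample up to sign.
\end{enumerate}
\end{lemma}
\begin{proof}
With $e=\dim K(v)$ we have $\alb_*\mu(x)^{e+1}=(e+1)\,\alb_*\mu(x)^e\cdot x_{J,v}$. By Theorem \ref{thm:univ}, the map $x\mapsto x_{J,v}$ is therefore equivariant under the stabilizer of $v$. It is nonzero since $\mu(\sigma)$ is symplectic. Schur's lemma gives (i).

For (ii) we may take $y\perp z$. The endomorphism of $H^{\mathrm{odd}}(X)$ defined by $\tau(y\wedge z)$ is a nonzero multiple of the Clifford product $yz$, which is invertible. The positive planes in the real span of the algebraic classes form a connected set, so it suffices to check ampleness for one of them. The GIT polarization of $M(v)$ has the form $\mu(x)$ with $x\in v^\perp$. Then $x^2>0$ and $x_{J,v}$ is ample, so the plane spanned by $v$ and $x$ will do.
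\end{proof}

\subsection{}
Fix $m\geq3$, choose $X$ with $H^2=98m+4$, and put
\[
v_1=(7,-H,7m),\qquad v_2=(1,0,-m),\qquad v_3=v_1+v_2.
\]
Then $v_1^2=4$, $v_2^2=2m$ and $\langle v_1,v_2\rangle=0$. The classes $v_1,v_2,\pt$ form a basis of the algebraic Mukai lattice. The space $V=\{v_1,v_2\}^\perp\subset H^{\mathrm{ev}}(X,\QQ)$ is isometric to $\U^{\oplus2}_\QQ\oplus\langle-4,-2m\rangle_\QQ$, and $\sigma\in V_\CC$.

We index the objects of \S\ref{ss:moduli} by $1,2,3$, and choose origins so that the Albanese maps are additive in exact sequences. Put
\[
\Sigma=K(v_1),\qquad K=K(v_2)\times K(v_3),\qquad Y=A\times\Sigma\times K,
\]
where $A$ is the identity component of $\{(g_2,g_3)\in J^2: i_{v_2}(g_2)=i_{v_3}(g_3)\}$. We identify the rational cohomology of $A$ and $J$ through the isogeny $(g_2,g_3)\mapsto i_{v_2}(g_2)$. The variety $A\times K$ is a finite \'etale cover of $Z=M_2\times_JM_3$, and $\dim Y=4m+6$.

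For $x\in v_1^\perp$ write $x_\Sigma=\mu_1(x)|_\Sigma$, and put $h=(v_2)_\Sigma$. The moduli space $M_1$ is fine, so $x_\Sigma$ is integral when $x$ is. For $x\in V_\CC$ write $\mu_2(x)-\mu_3(x)=x_A+x_K$ on $A\times K$, and put $x_Y=x_A+x_\Sigma+x_K$. By Lemma \ref{lem:alb},
\[
x_A=\tau\bigl((c_{v_2}v_2-c_{v_3}v_3)\wedge x\bigr),
\]
and this is nondegenerate for $x=\sigma+\bar\sigma$. Hence $\sigma_Y$ is a symplectic form on $Y$.

Let $F_2\in M_2$ and $F_3\in M_3$. We claim that every nonzero map $F_3\to F_2$ is surjective, with kernel in $M_1$. Measure slopes in units of $H$. As $F_3$ is slope-stable of slope $-1/8$, the image has $c_1=0$, so the cokernel has finite length $l$. A nonzero subsheaf of the kernel of rank $r<7$ has negative degree, and so has slope at most $-1/r<-1/7$. Thus the kernel is slope-stable. Its Mukai vector $v_1+l\,\pt$ must then have nonnegative square $4-14l$, and $l=0$.

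Since $\mathrm{Ext}^2(F_3,F_2)=\Hom(F_2,F_3)^\vee=0$, the relative $R\mathcal{H}om(\cF_3,\cF_2)$ on $A\times K$ is represented by a complex $E_0\to E_1$ of twisted vector bundles. The class $\cW=E_1-E_0$ has rank $2m$. Let $L\subset\PP(E_0)$ be the zero scheme of the induced section of $E_1(1)$, and let $p\colon L\to A\times K$ be the projection. Its fibres are the spaces $\PP\Hom(F_3,F_2)$. On $X\times L$ we have an exact sequence
\begin{equation}\label{eq:ses}
0\to\cF_1\to\cF_3\to\cF_2(1)\to0,
\end{equation}
where $\cF_1$ is a family of sheaves in $\Sigma$. This defines a morphism $j\colon L\to Y$.

\begin{proposition}\label{prop:L}
\begin{enumerate}[label=(\roman*)]
\item The scheme $L$ is a local complete intersection of pure dimension $2m+3$, and $j$ is finite. Outside a closed subset of $Y$ of dimension at most $1$, the map $j$ is an isomorphism onto a Lagrangian submanifold.
\item We have $j^*x_Y=0$ for all $x\in V_\CC$.
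\item There is a rational $(1,1)$-class $\lambda=\lambda_A+\lambda_\Sigma+\lambda_K$ on $Y$, with $\lambda_\Sigma=\pm h/2$, such that $j^*\lambda=\frac12c_1(\omega_L)$ and $v(j_*\OO_L)=e^{-\lambda}j_*[L]$.
\end{enumerate}
\end{proposition}
\begin{proof}
By construction, each component of $L$ has dimension at least $2m+3$. Let $L^\circ$ be the open set where $\Hom(F_3,F_2)$ is one-dimensional. There $p$ is an embedding, and hence so is $j$. A Zariski tangent vector to $L$ is a first order deformation of an exact sequence. The trace is additive on extension classes which preserve a filtration, so the tangent spaces of $L^\circ$ are isotropic for $\sigma_Y$. They thus have dimension at most $2m+3$, and $L^\circ$ is smooth and Lagrangian.

Consider now a line in $\PP\Hom(F_3,F_2)$, and let $\pi\colon X\times\PP^1\to X$ be the projection. From \eqref{eq:ses} we get
\begin{equation}\label{eq:pencil}
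R\pi_*\cF_1(-1)=F_2[-1],\qquad R\pi_*\cF_1(-2)=F_3[-1].
\end{equation}
The class $v_2$ is primitive modulo $\ZZ v_1$. By the first equality, the map $\PP^1\to\Sigma$ is therefore neither constant nor a multiple cover of its image. It follows that $j$ is finite. No finite map $\PP^2\to\Sigma$ exists, so $\dim\Hom(F_3,F_2)\leq2$. There are only countably many rational curves on $\Sigma$, and by \eqref{eq:pencil} each arises from countably many pairs $(F_2,F_3)$. So $L\setminus L^\circ$ is a finite union of lines. In particular $L$ has the expected dimension, and (i) is proved.

Put $t=c_1(\OO(1))$. For $x\in v_1^\perp$, the sequence \eqref{eq:ses} gives on $L$ the relation
\begin{equation}\label{eq:mu}
x_\Sigma=\mu_3(x)-\mu_2(x)-\langle x,v_2\rangle t,
\end{equation}
which implies (ii).

For (iii), write $[ab]\in K^0(L)$ for the relative $R\mathcal{H}om$ between the terms of \eqref{eq:ses} with indices $a$ and $b$. Serre duality gives $[ab]^\vee=[ba]$. Up to trivial bundles, $j^*T_Y=-[11]-[22]-[33]$, while the virtual tangent bundle of $L$ is
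\[
T_L=-[22]-[33]+[32]=-[11]-[22]-[21].
\]
Hence $T_L+T_L^\vee=j^*T_Y$ and $c_1(\omega_L)=c_1([21])$. As $[21]$ has rank $0$, its first Chern class is pulled back from a divisor class on $\Sigma\times M_2$, which restricts to $\pm h$ on $\Sigma$. Let $\lambda$ be half the pull-back of that class to $Y$. Then $\mathrm{td}(T_L)=j^*(e^{-\lambda}\sqrt{\mathrm{td}_Y})$, and we conclude by Grothendieck-Riemann-Roch.
\end{proof}

\subsection{}
Put $\ell=p_*[L]$ and $\ell_x=p_*(x_\Sigma\cap[L])$ for $x\in v_1^\perp$. These are classes on $A\times K$. By Lemma \ref{lem:alb}, the class $\theta=\tau(v_2\wedge v_3)$ is ample up to sign. The following computation will ensure that our cycle is nontrivial.

\begin{proposition}\label{prop:beta}
The class $\beta=\pr_{A*}(\ell\cdot\ell_{v_2})\in H^6(A,\QQ)$ is a nonzero multiple of $\theta^3$.
\end{proposition}
\begin{proof}
\textbf{Step 1: reduction to Hilbert schemes.}
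The description of $L$ as a zero scheme and \eqref{eq:mu} give
\[
\ell=c_{2m+1}(\cW),\qquad \ell_x=(\mu_3(x)-\mu_2(x))\,c_{2m+1}(\cW)-\langle x,v_2\rangle\,c_{2m+2}(\cW).
\]
The right-hand sides make sense on $M_2\times M_3$, and do not change when the universal sheaves are twisted by line bundles. For $x\in v_1^\perp$ and $y\in H^2(J)$ put
\[
I(x,y)=\int_Z\ell\cdot\ell_x\cdot\alb_3^*y.
\]
Up to sign, the class of $Z$ is the product of the classes $\mu_3(z)-\mu_2(z)$ over an integral basis of $H^{\mathrm{odd}}(X)$. So $I$ is an integral over $M_2\times M_3$ of a universal expression in $\ch\cF_2$ and $\ch\cF_3$. By Theorem \ref{thm:univ}, it is invariant under the common stabilizer $\Spin(V)$ of $v_2$ and $v_3$. The invariants of this group in $H^2(J)$ are the multiples of $\theta$, and it has none in $V$. Hence $\beta$ is a multiple of $\theta^3$, and $I(x,\theta)=0$ for $x\in V$. It remains to find some $x\in v_1^\perp$ with $I(x,\theta)\neq0$.

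By Theorem \ref{thm:univ} and Witt's theorem, this question depends only on the Gram matrix of $v_2,v_3$. For the rest of the proof we may therefore take
\[
H^2=4,\qquad v_3=(1,0,-m-2),\qquad v_2=(1,H,2-m).
\]
Then $Z$ parametrizes pairs $F_3=I_\xi\otimes P$ and $F_2=I_{\xi'}(H)\otimes P$, with $\xi\in X^{[m+2]}$, $\xi'\in X^{[m]}$ and $P\in\widehat X$. They are subject to the condition that a fixed isogeny $\widehat X\to X$ send $P$ to $s(\xi)-s(\xi')$, where $s$ is the sum map. Thus $Z$ is a finite \'etale cover of $X^{[m+2]}\times X^{[m]}$, and $\cW$ is the pull-back of $-R\mathcal{H}om(I_\xi,I_{\xi'}(H))$. Up to sign, $\alb_3^*\theta$ is pulled back from an ample class on $X\times X$ along $s\times s$.

Take $x=\pt$, which now lies in $v_1^\perp$. We have $\mu_2(x)=\mu_3(x)=0$ and $\ell_x=c_{2m+2}(\cW)$. For any $a,b$, define on $X^{[a]}\times X^{[b]}$ the class $\cW$ by the same formula, and put
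\[
\Gamma_{a,b}=(s\times s)_*\bigl(c_{a+b-1}(\cW)\,c_{a+b}(\cW)\bigr)\in H_2(X\times X,\QQ).
\]
It is enough to show that $\Gamma_{m+2,m}$ is effective and nonzero.

\textbf{Step 2: a trace.}
Let $\q_i(\alpha)$, $i\geq1$, be Nakajima's creation operators on $\bigoplus_aH^\bullet(X^{[a]})$, and let $\q_i^{\mathsf t}(\alpha)$ be their transposes. For even classes, $[\q_i^{\mathsf t}(\alpha),\q_j(\alpha')]=\delta_{ij}(-1)^{i-1}i\int_X\alpha\alpha'$. For a formal variable $z$ and $\alpha=H+z$, let $W(\alpha)$ be the operator with kernel $\sum_iz^ic_{a+b-i}(\cW)$ on $X^{[a]}\times X^{[b]}$. By \cite[Theorem 1]{CO},
\[
W(\alpha)=\exp\Bigl(\sum_{i\geq1}\frac{(-1)^{i-1}}{i}\q_i(\alpha)\Bigr)\exp\Bigl(\sum_{i\geq1}\frac1i\q^{\mathsf t}_i(\alpha)\Bigr).
\]
The signs in our normalization are fixed by the cases $a=0$ and $b=0$, which are Lehn's formula for tautological bundles \cite{Lehn}.

Let $\gamma_1,\gamma_2$ be elements of $H^1(X)$ with odd parameters as coefficients, so that they behave as even classes. Put $\hat q_r=q_re^{\gamma_r}$ for $r=1,2$. Let $D_r$ be multiplication by $q_r^ae^{s^*\gamma_r}$ on $H^\bullet(X^{[a]})$. The operator $\q_i$ adds a point with multiplicity $i$, so $D_r\q_i(\alpha)=\q_i(\hat q_r^{\,i}\alpha)D_r$. By the Lefschetz formula, the series
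\begin{equation}\label{eq:series}
\sum_{a,b}q_1^aq_2^b\int_{\Gamma_{a,b}}\tfrac12(\pr_1^*\gamma_1+\pr_2^*\gamma_2)^2
\end{equation}
is the coefficient of $z$ in the supertrace of $D_1W(H)^{\mathsf t}D_2W(\alpha)$.

We move the annihilation operators repeatedly around the trace, collecting a commutator each time they pass a creation operator. Each full turn multiplies the argument of $\q_i^{\mathsf t}$ by $(\hat q_1\hat q_2)^i$. What remains in the limit is the supertrace of $D_1D_2$, which is $1$ because $X^{[a]}$ has Euler characteristic $0$ for $a>0$. The result is
\[
\exp\int_X\sum_{i\geq1}\frac{(-1)^{i-1}(\hat q_1^{\,i}+\hat q_2^{\,i})\,\alpha H+(\hat q_1\hat q_2)^i(\alpha^2+H^2)}{i\,(1-(\hat q_1\hat q_2)^i)}.
\]
Modulo $z^2$ this equals $\exp\int_X(H^2+zH)\log\varphi(\hat q_1,\hat q_2)$, where
\[
\varphi=\prod_{i\geq0}\frac{(1+q_1^{i+1}q_2^i)(1+q_1^iq_2^{i+1})}{(1-(q_1q_2)^{i+1})^2}=\sum_{\nu\in\ZZ_{\geq0}^2}\varphi_\nu\,q^\nu.
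\]
With $\partial_r=q_r\partial/\partial q_r$, the series \eqref{eq:series} is therefore
\[
\tfrac12\sum_{r,r'}\varphi^2\bigl(\varphi\,\partial_r\partial_{r'}\varphi-\partial_r\varphi\,\partial_{r'}\varphi\bigr)\int_XH\gamma_r\gamma_{r'}.
\]
For $(k,l)\in\ZZ^2$ let $\iota_{(k,l)}\colon X\to X\times X$ send $x$ to $(kx,lx)$. Comparing coefficients, we find
\[
\Gamma_{a,b}=\tfrac12\sum_{\nu_1+\nu_2+\nu_3+\nu_4=(a,b)}\varphi_{\nu_1}\varphi_{\nu_2}\varphi_{\nu_3}\varphi_{\nu_4}\,(\iota_{\nu_1-\nu_2})_*[H].
\]
All the coefficients $\varphi_\nu$ are nonnegative. For $(a,b)=(m+2,m)$, the term with $\nu_1=(m,m)$, $\nu_2=0$ and $\nu_3=\nu_4=(1,0)$ is nonzero.
\end{proof}

\section{K3 surfaces of Picard rank 15}

\subsection{}
We return to the surface $X$ with $H^2=98m+4$. Let $V_\Sigma\cong V(2)$ be the image of $V$ in $H^2(\Sigma,\QQ)$. Its orthogonal complement $N\subset H^2(\Sigma,\ZZ)$ has signature $(1,15)$, lies in $\NS(\Sigma)$, and contains $h$. We write $\delta=\delta_N+\delta_V$ for the corresponding decomposition of a class.

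\begin{lemma}\label{lem:N}
\begin{enumerate}[label=(\roman*)]
\item If $\delta\in\NS(\Sigma)\setminus N$, then $\delta_V^2<-6$.
\item The lattice $N$ contains an ample class. It also contains the fibre class $f$ of an elliptic fibration on $\Sigma$ which has a divisor of fibre degree $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By unimodularity, the functional $x\mapsto\delta\cdot x_\Sigma$ on $v_1^\perp$ is the pairing with an integral class. This class is orthogonal to $\sigma$, so it lies in $\ZZ v_1+\ZZ v_2+l\,\pt$ for some $l\in\ZZ$. Let $w$ be the projection of $\pt$ to $V$, so that $w^2=-\frac{49}4-\frac1{2m}$. Then $\delta_V=\frac l2w_\Sigma$ and $\delta_V^2=\frac{l^2}2w^2$, which gives (i).

The class $x=(0,7H,-H^2)$ lies in $v_1^\perp$. For a suitable sign, $D=\pm x_\Sigma$ is the Donaldson class, which is nef \cite[\S8.2]{HL}. We compute $D_N^2=2H^2(49+2/m)$ and $D_V^2=-4H^2/m$, so $D_N^2>2|D_V^2|$. Let $\delta\notin N$ be the class of a $(-2)$-curve. By (i), $\delta_N^2=-2-\delta_V^2>\frac12|\delta_V^2|$. The Hodge index theorem gives
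\[
(\delta_N\cdot D_N)^2\geq\delta_N^2D_N^2>\delta_V^2D_V^2=(\delta_V\cdot D_V)^2.
\]
As $\delta\cdot D\geq0$, it follows that $\delta_N$ lies in the positive cone. Hence $\delta$ is positive on every nonzero class in the closed positive cone of $N$.

Consequently, any such class can be made nef by reflections in $(-2)$-curves whose classes belong to $N$. Starting with a positive class orthogonal to no root of $N$, we obtain an ample class. The discriminant group of $N$ has at most $6$ generators, so $N$ has $\U$ as a direct summand \cite[Corollary 1.13.5]{Nik2}. Starting with a primitive isotropic vector of this summand, we obtain $f$.
\end{proof}

\subsection{}
For each large integer $n\geq3$ there is a simple vector bundle $G$ on $\Sigma$ of rank $2$, with $c_1=0$ and $c_2=n+m+2$ \cite[\S5.1]{HL}. Fix one, and put $u=2-n\,\pt\in H^\bullet(\Sigma,\QQ)$. Since $\lambda_\Sigma^2=m$, we have
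\begin{equation}\label{eq:G}
v(G)=e^{-\lambda_\Sigma}(u+2\lambda_\Sigma).
\end{equation}
For $\gamma\in V^{1,1}$ and $c\in\hbar\CC[[\hbar]]$, consider the class $b=\lambda+\gamma_Y+c\,\bar\sigma_Y$. The quantization of \S\ref{ss:twist} is a product
\[
\cQ^b_Y=\cQ^b_A\boxtimes\cQ^b_\Sigma\boxtimes\cQ^b_K.
\]
Given $\gamma$, we choose $c$ so that $G$ lifts for $\cQ^b_\Sigma$. This can be done order by order. Indeed, the obstruction to extending a lift modulo $\hbar^i$ lies in $H^2(\mathcal{E}nd\,G)=H^2(\OO_\Sigma)\cdot\mathrm{id}$, and the coefficient of $\hbar^i$ in $c$ changes it by an arbitrary multiple of $\bar\sigma_\Sigma\cdot\mathrm{id}$. From now on the quantizations depend only on $\gamma$.

\begin{proposition}\label{prop:K3}
There exist a $\mathrm{K}3$ surface $\Sigma'$, an equivalence $\Phi\colon D^b(\Sigma)\to D^b(\Sigma')$, and a primitive sublattice $P\subset\NS(\Sigma')$ of rank $15$ containing an ample class, with the following properties.
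\begin{enumerate}[label=(\roman*)]
\item The space $P_\QQ^\perp$ is isometric to $\U_\QQ^{\oplus2}\oplus\langle-2,-m,-n\rangle_\QQ$.
\item For each $\gamma$, the equivalence $\Phi$ transforms $\cQ_\Sigma^b$ into a gerbe on a formal deformation $\mathcal{S}_\gamma$ of $(\Sigma',P)$. Some object $E$ of nonzero rank lifts for it.
\item The Kodaira-Spencer classes $\kappa_\gamma$ of the $\mathcal{S}_\gamma$ fill an affine hyperplane, not containing $0$, in the $5$-dimensional space of first order deformations of $(\Sigma',P)$.
\end{enumerate}
\end{proposition}
\begin{proof}
A smooth curve $C\subset\Sigma$ with class in $N$ is Lagrangian, and $b|_C=\lambda_\Sigma|_C$. If $[C]\in2N$, Proposition \ref{prop:lift} shows that $e^{-\lambda_\Sigma}[C]$ is liftable. Such curves span $N_\QQ$ by Lemma \ref{lem:N}. By \eqref{eq:G}, every class in
\[
\widetilde N=e^{-\lambda_\Sigma}(N_\QQ\oplus\QQ u)
\]
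is then liftable. This subspace of the Mukai lattice has signature $(2,15)$, and its complement is isometric to $V(2)\oplus\langle-n\rangle$.

Write $-\lambda_\Sigma\cdot f=d/r$ in lowest terms, with $r\in\{1,2\}$. Apply Proposition \ref{prop:lift} to a connected \'etale cover of degree $r$ of a smooth fibre. We find that all stable bundles of rank $r$ and degree $d$ on that fibre lift. By \cite{Bri}, these bundles form an open subset of a fine moduli space $\Sigma'$. It is a K3 surface, and there is an equivalence $\Phi$ with a sheaf as kernel which sends them to points, up to shift. In particular $\pt\in\Phi(\widetilde N)$.

The first Chern classes of the elements of rank $0$ in $\Phi(\widetilde N)$ span a space $P_\QQ$ of signature $(1,14)$. Let $P$ be its lattice of integral classes. Then $P_\QQ^\perp\cong\widetilde N^\perp$, which gives (i).

No root of $\NS(\Sigma')$ is orthogonal to $P$. Indeed, such a root would correspond to an integral algebraic class $e^{-\lambda_\Sigma}(a,\delta_V+a'f,an/2)$ on $\Sigma$, with $a\in\ZZ$, $a'\in\QQ$ and $\delta_V^2-a^2n=-2$. As $\delta_V^2\leq0$, this forces $a=0$ and $\delta_V^2=-2$, against Lemma \ref{lem:N}.(i). After composing $\Phi$ with spherical twists in the sheaves $\OO_C(-1)$ for finitely many $(-2)$-curves $C$, we may thus assume that $P$ contains an ample class. These twists have sheaves as kernels, and they fix general points.

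Apply Theorem \ref{thm:ABP} to each factor of $\Phi$. By Lemma \ref{lem:comm}, the resulting quantization of $\Sigma'$ is a gerbe on a formal deformation $\mathcal{S}_\gamma$. Let $E$ be the transform of one of the above line bundles on a fixed ample curve. It lifts, its rank is nonzero, and $v(E)$ is independent of $\gamma$. If $F$ lifts and has rank $0$, then $\det(F\otimes E^\vee)$ extends to $\mathcal{S}_\gamma$. So a nonzero multiple of each line bundle in $P$ extends. In characteristic zero, the line bundle itself then extends. This proves (ii).

The class of the transformed quantization in $HH^2(\Sigma')$ has no bivector part, and its component in $H^1(T_{\Sigma'})$ is $\kappa_\gamma$. The line bundle $\det E$ extends as a sheaf twisted by the $\mathrm{rk}(E)$-th power of the gerbe. So the component in $H^2(\OO_{\Sigma'})$ is a fixed multiple of $\kappa_\gamma\cdot c_1(E)$. By Theorem \ref{thm:ABP}, there is thus a linear map, independent of $\gamma$, sending $\kappa_\gamma$ to the class of $\cQ^b_\Sigma$ in $HH^2(\Sigma)/H^2(\OO_\Sigma)$. By Remark \ref{rmk:first}, these images fill an affine subspace of dimension $\dim V^{1,1}=4$ which misses the origin. The source of the linear map has dimension $5$, so the map is injective, and (iii) follows.
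\end{proof}

\subsection{}
We next relate $\mathcal{S}_\gamma$ to an abelian variety. Put $A'=A\times\widehat A$.

\begin{proposition}\label{prop:cycle}
For each $\gamma$ there exist a projective formal deformation $\mathcal{A}_\gamma$ of $A'$ and a perfect complex on $\mathcal{A}_\gamma\times\mathcal{S}_\gamma$ whose $\ch_2$ induces a nonzero map $H^{2,0}(\Sigma')\to H^{2,0}(A')$ on the closed fibre.
\end{proposition}
\begin{proof}
\textbf{Step 1: eliminating $K$.}
By Propositions \ref{prop:lift} and \ref{prop:L}, the class $e^{-\lambda}j_*[L]$ is liftable for $\cQ^b_Y$. Composing it along $\Sigma$ with the dual of $e^{-\lambda_\Sigma}h$, we see that $e^{-\lambda_A-\lambda_K}\ell_{v_2}$ is liftable on $A\times K$. We compose the dual of this class with $e^{-\lambda}j_*[L]$ along $K$. We then pull back by the isogeny $\epsilon(a,a')=(a'-a,a'+a)$ of $A\times A$.

For $y\in H^2(A)$ put $\tilde y=\epsilon^*(\pr_2^*y-\pr_1^*y)$, which lies in $H^1(A)\otimes H^1(A)$. Let
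\[
\Xi=\epsilon^*\pr_{A\times A\times\Sigma,*}(\ell_{v_2}\cdot j_*[L])\in H^{10}(A\times A\times\Sigma,\QQ),
\]
where $\ell_{v_2}$ involves the first copy of $A$ and $j_*[L]$ the second. We have shown that $e^{-\tilde\lambda_A-\lambda_\Sigma}\,\Xi$ is liftable for $\cQ\boxtimes\cQ^b_\Sigma$. Here $\cQ$ is the quantization of $(A\times A,\tilde\sigma_A)$ twisted by $\tilde b_A$.

For $x\in V_\CC$ we have $x_Y\cdot j_*[L]=0$. Since $x_\Sigma\cdot h=0$, also $(x_A+x_K)\,\ell_{v_2}=0$. Therefore $(\tilde x_A+x_\Sigma)\,\Xi=0$. Writing $\Xi(y)=\int_\Sigma\Xi\cdot y$, we obtain
\begin{equation}\label{eq:rel}
\Xi(x_\Sigma)=-\tilde x_A\,\Xi(1),\qquad 2\langle x,x\rangle\,\Xi(\pt)=\tilde x_A^2\,\Xi(1).
\end{equation}
The class $\Xi(1)$ has degree $6$, and its restriction to $\{0\}\times A$ is the class $\beta$ of Proposition \ref{prop:beta}.

\textbf{Step 2: the deformation of $A'$.}
Let $\Psi\colon D^b(A\times A)\to D^b(A')$ be the Fourier-Mukai transform in the second variable. The subvarieties $\{0\}\times A$ and $A\times\{0\}$ are Lagrangian, and $\tilde b_A$ vanishes on both. So their structure sheaves lift, by Proposition \ref{prop:lift}. Up to shift, their transforms are the structure sheaves of a point and of $A'$. By Theorem \ref{thm:ABP} and Lemma \ref{lem:comm}, $\Psi$ turns $\cQ$ into a formal deformation $\mathcal{A}_\gamma$ of $A'$ with trivial gerbe.

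A real class $y\in H^2(A)$ defines by contraction a real linear map $l_y\colon\mathrm{Lie}(A)\to\mathrm{Lie}(\widehat A)$. We scale it so that the shear $\psi_y(a,\xi)=(a,\xi+l_y(a))$ adds $\tilde y$ to the Poincar\'e class. Then, in cohomology,
\[
\Psi(e^{\tilde y}\alpha)=\psi_y^*\Psi(\alpha).
\]
The map $l_y$ is $\CC$-linear if $y$ has type $(1,1)$, and antilinear if $y$ has type $(2,0)+(0,2)$. In particular $\psi=\psi_{-\lambda_A}$ is a quasi-isogeny of $A'$, and $e^{-\lambda_\Sigma}\psi^*\Psi(\Xi)$ is liftable on $A'\times\Sigma$.

\textbf{Step 3: the polarization.}
Let $\phi(y)$ be the component of degree $2$ of $\Psi(\Xi(y))$. The lowest term of $\Psi(\Xi(1))$ is $\phi(1)=\hat\beta\in H^2(\widehat A)$, the Fourier transform of $\beta$. By Proposition \ref{prop:beta}, $\hat\beta$ is ample up to sign.

Take $x=\sigma+\bar\sigma$. Then $\langle x,x\rangle>0$, and $l=l_{x_A}$ is an antilinear isomorphism. By \eqref{eq:rel}, the classes $\Psi(\Xi(x_\Sigma))$ and $\Psi(\Xi(\pt))$ have no term of degree $0$, and for all real $t$ we have
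\[
\psi_{tx_A}^*\hat\beta=\hat\beta-t\,\phi(x_\Sigma)+t^2\langle x,x\rangle\,\phi(\pt).
\]
The linear term is nonzero because $\hat\beta$ and $l$ are nondegenerate. Hence $\phi(\sigma_\Sigma)\neq0$. The quadratic term gives $\langle x,x\rangle\phi(\pt)=l^*\hat\beta$. An antilinear isomorphism pulls a positive $(1,1)$-form back to a negative one. It follows that
\[
\phi(u)=2\hat\beta-\frac{n}{\langle x,x\rangle}\,l^*\hat\beta
\]
is ample on $A\times\widehat A$, up to sign.

The class $e^{-\lambda_\Sigma}u$ is liftable on $\Sigma$. Composing with its dual, we find that $\psi^*\Psi(\Xi(u))$ is liftable on $A'$. Taking a determinant, we see that an ample line bundle with class proportional to $\psi^*\phi(u)$ extends to $\mathcal{A}_\gamma$. So $\mathcal{A}_\gamma$ is projective.

Finally, take a complex which lifts a nonzero multiple of $e^{-\lambda_\Sigma}\psi^*\Psi(\Xi)$. Apply the lift of $\Phi$, and tensor with the dual of the lift of $E$. We obtain an untwisted perfect complex on $\mathcal{A}_\gamma\times\mathcal{S}_\gamma$. Its $\ch_2$ sends a generator of $H^{2,0}(\Sigma')$ to a nonzero multiple of $\psi^*\phi(\sigma_\Sigma)$.
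\end{proof}

\subsection{}
Since $P$ contains an ample class, there is a smooth projective family $\mathcal{S}\to B$ of $P$-polarized K3 surfaces, over a smooth irreducible variety of dimension $5$, which is formally universal at a point $0$ with fibre $\Sigma'$.

\begin{theorem}\label{thm:family}
The Kuga-Satake correspondence is algebraic for every fibre of $\mathcal{S}\to B$.
\end{theorem}
\begin{proof}
Let $\Bbbk\subset\CC$ be a countable algebraically closed field over which the family and the point $0$ are defined. Each $\mathcal{S}_\gamma$ is induced by an arc $\mathrm{Spec}\,\CC[[\hbar]]\to B$ with tangent vector $\kappa_\gamma$. The tangent cones at $0$ of the proper closed subvarieties defined over $\Bbbk$ are countably many proper cones. By Proposition \ref{prop:K3}.(iii), we can choose $\gamma$ so that $\kappa_\gamma$ lies in none of them. The generic point of the arc then maps to the generic point of $B_\Bbbk$.

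By Grothendieck's existence theorem, $\mathcal{A}_\gamma$, $\mathcal{S}_\gamma$ and the cohomology sheaves of the complex of Proposition \ref{prop:cycle} are algebraic over $\CC[[\hbar]]$. The generic fibre of $\mathcal{A}_\gamma$ is an abelian variety. The class $\ch_2$ induces a map between the free modules of relative $2$-forms. This map is nonzero modulo $\hbar$, so it is nonzero on the generic fibre.

A very general $s\in B(\CC)$ also lies over the generic point of $B_\Bbbk$. Hence there is an isomorphism $\overline{\CC((\hbar))}\cong\CC$ which carries the geometric generic fibre of $\mathcal{S}_\gamma$ to $\mathcal{S}_s$. Moreover $\Htr(\mathcal{S}_s,\QQ)=P_\QQ^\perp$, with Hodge group $\SO(P_\QQ^\perp)$. So Lemma \ref{lem:any} applies to $\mathcal{S}_s$.

After a finite \'etale base change, the Kuga-Satake varieties of $P^\perp$ form an abelian scheme over $B$, and the correspondence is a flat class \cite{Del}. This class is algebraic on the very general fibre. By specialization, it is algebraic on every fibre.
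\end{proof}

\subsection{}
We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:HC} it is enough to prove (i). Put $T=\Htr(S,\QQ)$.

Assume first that $k=2$. The complement of $T$ in $\U_\QQ^{\oplus4}\oplus\langle-2\rangle_\QQ$ contains a positive plane $\langle m,n\rangle$. Multiplying by squares, we may take $m\geq3$ and $n$ to be integers, with $n$ as large as we like. By Witt's theorem, $T$ embeds into $\U^{\oplus2}_\QQ\oplus\langle-2,-m,-n\rangle_\QQ=P_\QQ^\perp$. This gives a point in the period domain of $P^\perp$, whose orbit under $\SO(P^\perp_\QQ)$ is dense. The period map of $\mathcal{S}\to B$ is open near $0$, so $T$ is Hodge isometric to $\Htr(\mathcal{S}_s,\QQ)$ for some $s$. The isometry is algebraic by \cite{Bus}. We conclude by Theorem \ref{thm:family} and Remark \ref{rmk:funct}.

For the other values of $k$ we use the similitudes of \cite{Var23}. Let $p\in\{2,3\}$. The invariant lattice of a symplectic automorphism of order $p$ of a K3 surface has signature $(3,11)$ or $(3,7)$. As $\dim T\leq7$, the Hasse-Minkowski theorem embeds $T$ into its rational span. By the surjectivity of the period map and \cite{Nik1}, $T$ is then Hodge isometric to the transcendental part of a K3 surface with such an automorphism. Let $S'$ be the minimal resolution of the quotient. Using \cite{Bus} again, we get an algebraic Hodge isometry $T(p)\cong\Htr(S',\QQ)$, and $T(p)$ embeds into $\U_\QQ^{\oplus4}\oplus\langle-pk\rangle_\QQ$. After at most two such steps we reach the case $k=2$, and Remark \ref{rmk:funct} applies.
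\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If $\rho(S)\geq16$, then $T$ has dimension at most $6$. There is no local obstruction at finite primes to an embedding of codimension at least $3$, so $T$ embeds into $\U_\QQ^{\oplus4}\oplus\langle-2\rangle_\QQ$.

Let $\rho(S)=15$, and let $d>0$ be the discriminant of $\NS(S)$. By Meyer's theorem, $T\cong\U^{\oplus2}_\QQ\oplus Q(-1)$ for a positive ternary form $Q$ of determinant $d$. By Witt's theorem, $T$ embeds into $\U_\QQ^{\oplus4}\oplus\langle-k\rangle_\QQ$ if and only if $Q$ represents $k$. This happens if and only if $-kd$ is not a square in $\QQ_p$ for each prime $p$ at which $Q$ is anisotropic. Equivalently, $\QQ(\sqrt{-kd})$ splits $C^+(T)$.

The primes at which $Q$ is anisotropic divide $2d$. Choose $k\mid6$ so that $kd$ has odd valuation at $2$ and at $3$. Under the hypothesis on $d$, it then has odd valuation at every prime dividing $2d$, and Theorem \ref{thm:main} applies.

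Finally, for arbitrary $d$, some positive rational multiple $Q(a)$ of the form represents $2$. By the surjectivity of the period map, $T(a)$ is the transcendental part of a K3 surface, and that surface satisfies the hypothesis of the theorem.
\end{proof}

\end{document}
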